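\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\LL}{\mathcal L}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\js}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\vv}{\mathbf v}

\begin{document}

\title{\bf The Goldbach problem \\ with primes of the form $u^2+v^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that almost all integers $n\equiv 2\pmod 4$ are sums of two primes of the form $u^2+v^4$, and that all large multiples of $4$ are sums of four such primes. We obtain asymptotic formulas in both problems, and also in the ternary Goldbach problem with two primes of this form.
\end{abstract}

\paragraph{Notations.}

Throughout, $x$ is large, $\LL=\log x$ and $Y=x^{1/4}$. The letter $p$ stands for a prime, $q$ for a positive integer and $\varepsilon$ for any small positive number. Further, $A$ and $B$ are positive constants, while $H$ and $K$ are powers of $[\LL]$ with fixed positive integer exponents. The constant $C$ may change from place to place, but it never depends on $A$, $B$ or these exponents. Implied constants may depend on all fixed parameters and are not effective.

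The symbols $\tau$, $\mu$, $\varphi$, $e(\alpha)$, $\|\alpha\|$ have their standard meaning. We write $(u,v)$ for a greatest common divisor and $\langle u,v\rangle$ for a pair. The number of roots of $\nu^2\equiv-1\pmod d$ is $\rho(d)$, and the number of integers $v$ with $v^2=l$ is $\mathfrak z(l)$. The letters $w,y,z$ denote Gaussian integers. We call $z=r+is$ {\it primitive} if $(r,s)=1$, {\it primary} if $z\equiv1\pmod{2+2i}$, and {\it normalized} if $r$ is odd and positive and $s$ is even. Finally, $\mathfrak M(Q)$ is the set of numbers $h/q+\theta$ with $q\le Q$, $(h,q)=1$ and $|\theta|\le Q/x$.

\section{Introduction and statement of the results.}

By the theorem of Vinogradov \cite{Vin}, every large odd number is a sum of three primes. The same method shows that almost all even numbers are sums of two (see \cite{Vaug}, Ch.~3). One may ask whether these statements survive when the primes must be values of a given polynomial in two variables.

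For Linnik's primes $k^2+m^2+1$, Matom\"aki \cite{Mato} and Tolev \cite{Tol1} treated the binary problem with one restricted prime, and Tolev \cite{Tol2} found an asymptotic formula in the ternary problem with two. Ter\"av\"ainen \cite{Ter} proved the existence of solutions with all the primes restricted. Grimmelt \cite{Gri} obtained the three primes theorem for the primes $k^2+p^2$ of Fouvry and Iwaniec \cite{FoI}. Each of these sets has $\gg x\LL^{-2}$ elements up to $x$.

Here we deal with a much thinner set. Let $a(n)$ be the number of solutions of
\[
 u^2+v^4=n,\qquad u,v\in\mathbb Z,\qquad (u,v)=1 .
\]
Friedlander and Iwaniec \cite{FI} proved that
\begin{equation}\label{FI}
 \sum_{p\le x}a(p)\log p=\frac{16\kappa}{\pi}x^{3/4}+O\Big(x^{3/4}\frac{\log\LL}{\LL}\Big),
 \qquad \kappa=\int_0^1\sqrt{1-t^4}\,dt .
\end{equation}
Goldbach type theorems are known for thin sets of other kinds, such as Piatetski-Shapiro primes \cite{BF}. For the primes $u^2+v^4$ we know of none in the literature, not even the statement that every large integer is a sum of boundedly many of them.

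Let $G(h,q)$ be the mean value of $e(h(u^2+v^4)/q)$ over those $u,v$ modulo $q$ for which $(u^2+v^4,q)=1$. For $k\ge2$ put
\begin{gather*}
 R_k(n)=\sum_{p_1+\dots+p_k=n}\ \prod_{j=1}^k a(p_j)\log p_j,\qquad
 c_k=\Big(\frac{12\kappa}{\pi}\Big)^k\frac{\Gamma(3/4)^k}{\Gamma(3k/4)},\\
 \Psi_k(q,n)=\sum_{\substack{h \bmod q\\ (h,q)=1}}G(h,q)^k e(-hn/q),\qquad
 \mathfrak S_k(n)=\sum_{q=1}^\infty\Psi_k(q,n).
\end{gather*}
Odd primes of our form are congruent to $1$ modulo $4$. This turns out to be the only obstruction.

\begin{theorem}\label{T1}
We have
\begin{equation}\label{bin}
 \sum_{n\le x}\big|R_2(n)-c_2\mathfrak S_2(n)n^{1/2}\big|^2\ll x^2\LL^{-2+\varepsilon}.
\end{equation}
With $O(x\LL^{-2+\varepsilon})$ exceptions, every $n\le x$ with $n\equiv2\pmod4$ is a sum of two primes of the form $u^2+v^4$.
\end{theorem}

\begin{theorem}\label{T2}
For large odd $n$,
\[
 \sum_{p_1+p_2+p_3=n}a(p_1)a(p_2)\prod_{j=1}^3\log p_j
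 =\frac23c_2\mathfrak S(n)n^{3/2}+O\big(n^{3/2}(\log n)^{-1/2+\varepsilon}\big),
\]
where $\mathfrak S(n)=\prod_p\big(1-\Psi_2(p,n)/(p-1)\big)\asymp1$. Moreover, there is a solution in which $p_1,p_2$ have the form $u^2+v^4$ and $p_3$ has the form $k^2+m^2+1$.
\end{theorem}

\begin{theorem}\label{T3}
Fix $k\ge4$. For large $n\equiv k\pmod 4$ we have $\mathfrak S_k(n)\asymp1$ and
\[
 R_k(n)=c_k\mathfrak S_k(n)n^{3k/4-1}\Big(1+O\Big(\frac{\log\log n}{\log n}\Big)\Big).
\]
\end{theorem}

Thus every large multiple of $4$ is a sum of four primes $u^2+v^4$. Since $2=1^2+1^4$, every large integer is a sum of at most six.

These results rest on an extension of \eqref{FI} to the exponential sum
\[
 S(\alpha)=\sum_{p\le x}a(p)(\log p)\,e(\alpha p).
\]

\begin{theorem}\label{T4}
Let $Q=\LL^B$, where $B$ is a sufficiently large constant. Put
\[
 S^*(\alpha)=\frac{12\kappa}{\pi}\,G(h,q)\int_0^x t^{-1/4}e(\theta t)\,dt
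\]
for $\alpha=h/q+\theta\in\mathfrak M(Q)$, and $S^*(\alpha)=0$ for $\alpha\notin\mathfrak M(Q)$. Then, uniformly in $\alpha$,
\[
 S(\alpha)=S^*(\alpha)+O\big(x^{3/4}\LL^{-1}\log\LL\big).
\]
\end{theorem}

The main new work concerns the minor arcs. As in \cite{FI}, Cauchy's inequality turns the relevant bilinear form into sums over plane lattices. (Grimmelt \cite{Gri} also meets lattice sums, with a quadratic phase, in his denser problem.) If our sums are large, then Weyl's inequality gives a condition on the shortest lattice vectors, which does not directly locate $\alpha$. We show that it forces a {\it linear} sum over $u^2+v^4\le X$ to be large, for a smaller $X$ and moduli of size about $X^{1/2}$. For such moduli $u$ no longer runs over a long progression. We estimate this sum in Lemma~\ref{L7} by covering its range with short parabolas.

On the major arcs we follow the plan of \cite{FI}, where it is noted that fixed progressions can be handled. We need growing moduli, so we give the argument, with a shorter lattice point count, and quote only general estimates from that paper. The passage from Theorem~\ref{T4} to the other theorems uses Bourgain's method \cite{Bou} for large values.

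We do not settle the ternary problem with all three primes of the form $u^2+v^4$. By our approach it would need an essentially sharp bound for the third moment of $S(\alpha)$, and we control only moments of order slightly below four.

\section{Some lemmas.}

We begin with the inequalities of Weyl and Vinogradov in inverse form. Proofs can be found in \cite{GT}, Sections 3 and 4.

\begin{lemma}\label{L1}
Let $0<\delta<1/2$ and $1\le k\le4$.

{\rm(i)} Let $f(j)=\theta j^k+\dots$ be a real polynomial and $I$ an interval containing at most $T$ integers. Suppose that $|\sum_{j\in I}e(f(j))|\ge\delta T$, or that $\|f(j)\|\le\delta/10$ for at least $\delta T$ integers $j\in I$. Then $\|q\theta\|\le\delta^{-C}T^{-k}$ for some $q\le\delta^{-C}$.

{\rm(ii)} If $\|\theta j\|\le\eta\le\delta/10$ for at least $\delta T$ integers $1\le j\le T$, then $\|q\theta\|\le\eta\delta^{-C}/T$ for some $q\le\delta^{-C}$. $\square$
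\end{lemma}

The next lemma will be used to discard inconvenient terms.

\begin{lemma}\label{L2}
Fix $k$, and allow $C$ to depend on it.

{\rm(i)} Let $F=u^2+v^4$, or $F=r_1u^2-r_2v^2$ with $(r_1,r_2)=1$ and $|r_j|\le x$. If $x^{1/100}\le U,V\le x$, then
\[
 \sum_{|u|\le U,\ |v|\le V,\ F\ne0}\tau(F)^k\ll UV\LL^C .
\]

{\rm(ii)} Consider the pairs with $0<n=u^2+v^4\le2x$ such that $\tau(n)>H$, or $f^2\mid n$ for some $f>H$, or $n$ lies in a given interval of length $x/H$. The sum of $\tau(n)^k$ over these pairs is $O(x^{3/4}\LL^CH^{-1/4})$.
\end{lemma}

{\bf Proof:} Every $n$ has a divisor $d\le n^{1/1000}$ with $\tau(n)\le(2\tau(d))^C$ (\cite{FI}, Lemma 2.2). The proportion of pairs modulo $p^j$ with $p^j\mid F$ is at most $4p^{-\max(1,j/2)}$. Summing over $d\le x^{1/100}$, we get (i).

In (ii) the case $\tau(n)>H$ follows from (i) with $k+1$ in place of $k$. In the other cases it suffices, by Cauchy's inequality, to bound the number of pairs by $O(x^{3/4}\LL^CH^{-1/2})$. For the interval this holds because $u^2+v^4\le t$ has $4\kappa t^{3/4}+O(t^{1/2}+1)$ solutions. The pairs with $v=0$ or $f>x^{0.3}$ number $O(x^{0.7+\varepsilon})$. For given $f$ and $v\ne0$, the variable $u$ lies in $O(\tau(f)(f,v^2))$ classes modulo $f^2$, and $\sum_{0<|v|\le2Y}(f,v^2)\ll Y\tau(f)f^{1/2}$. So the remaining pairs number
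\[
 \ll\sum_{H<f\le x^{0.3}}Y\tau(f)^2f^{1/2}\big(x^{1/2}f^{-2}+1\big)\ll x^{3/4}\LL^CH^{-1/2}.\qquad\square
\]

Next we adapt the argument of \cite{FoI} and \cite{FI}, Section 3, to residue classes. Put
\[
 g(d)=\frac{\rho(d)}{d}\prod_{p\mid d}\frac{p}{p+1}.
\]

\begin{lemma}\label{L3}
Let $t\le x$, $q\le\LL^A$ and $(u_0^2+v_0^4,q)=1$. Let $\mathcal N_d$ count the coprime $u,v$ with $u\equiv u_0$, $v\equiv v_0\pmod q$, $u^2+v^4\le t$ and $d\mid u^2+v^4$. Then
\[
 \sum_{\substack{d\le x^{0.71}\\ (d,q)=1}}
 \Big|\mathcal N_d-g(d)\frac{4\kappa t^{3/4}}{q^2}\prod_{p\nmid q}\big(1-p^{-2}\big)\Big|\ll x^{3/4}\LL^{-A}.
\]
\end{lemma}

{\bf Proof:} For coprime $u,v$ the divisibility condition means that $u\equiv\nu v^2\pmod d$ for exactly one root $\nu$ of $\nu^2\equiv-1\pmod d$. We sum over $\nu$ and detect coprimality by $\sum_{f\mid(u,v)}\mu(f)$, where necessarily $(f,q)=1$. By Lemma~\ref{L2} we may suppose that $f\le H$, with $H$ large in terms of $A$.

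Put $\eta=1/1000$. With an error $O(x^{3/4-\eta/2})$ we omit $v=0$ and replace the cutoff by a smooth weight $F(u^2+v^4)$. Here $F=1$ on $[0,t]$, $F=0$ outside $[-x^{1-\eta},t+x^{1-\eta}]$, and $F^{(j)}\ll x^{-j(1-\eta)}$.

Fix $f$, a range $D<d\le2D$ and the value of $k=qf/(d,f)$. Represent $\nu$ by a multiple of $q$. For $v\equiv v_0\pmod q$ with $f\mid v$, the conditions on $u$ become $u\equiv\nu v^2+u_1\pmod{dk}$. Here $u_1$ does not depend on $v$, and $u_1/dk$ is a multiple of $1/q$. We fix this fraction modulo $1$ as well. By Poisson's formula the sum over $u$ is
\[
 \sum_h e\Big(\frac{h(\nu v^2+u_1)}{dk}\Big)\int F(d^2k^2\xi^2+v^4)e(-h\xi)\,d\xi .
\]
After summation over $v$, the term $h=0$ gives $4\kappa t^{3/4}(d,f)/(dq^2f^2)+O(x^{3/4-\eta/2}/d)$. Summing over $\nu$ and $f$, we obtain the stated main term. The tail $f>H$ costs $O(x^{3/4}\LL^C/H)$ in all.

The terms with $|h|>Dx^{2\eta-1/2}$ are negligible by partial integration. In the others $\xi\ll x^{1/2}/D$. We separate $d$ from $v$ by Fourier inversion of $F$, using $\int|\widehat F|\ll x^\eta$, and collect the terms with $hv^2=l$. Their contribution is
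\[
 \ll\frac{x^{1/2+\eta}}{D}\sum_{d,\nu}\Big|\sum_{0<|l|\ll Dx^{2\eta}}b_l\,e\Big(\frac{l\nu}{dk}\Big)\Big|,
 \qquad\text{where}\quad\sum_l|b_l|^2\ll Dx^{3\eta-1/4}.
\]
An arc of length $1/D$ contains $O(1)$ of the points $\nu/d$ (\cite{FI}, Lemma 3.2). Hence an arc of length $1/(kD)$ contains $O(1)$ of the $O(D)$ points $\nu/dk$. Cauchy's inequality and the large sieve give the bound $x^{3/8+4\eta}D^{1/2}\ll x^{0.74}$. $\square$

Primes will be detected by the asymptotic sieve of Friedlander and Iwaniec \cite{FI2}. For $1\le E\le x^{0.3}$ write
\[
 \gamma(n)=\mu(n)\sum_{l\mid n,\ l\le E}\mu(l).
\]

\begin{lemma}\label{L4}
There is an absolute constant $A_0$ with the following property. Fix $B$, and let $|b(n)|\le a(n)$. Suppose that for all $t\le x$, all $E$ as above and all $N$ with $x^{0.33}\le N\le x^{1/2}\LL^{-B}$ we have
\begin{align}
 \sum_{d\le x^{0.71}}\Big|\sum_{n\le t,\ d\mid n}b(n)-g(d)\sum_{n\le t}b(n)\Big|&\ll x^{3/4}\LL^{-A_0},\label{I}\\
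 \sum_m\Big|\sum_{\substack{N<n\le2N,\ mn\le x\\ (n,2m)=1}}\gamma(n)b(mn)\Big|&\ll x^{3/4}\LL^{-A_0},\label{II}
\end{align}
and that the same holds with $a$ in place of $b$. Then
\begin{equation}\label{asp}
 \sum_{p\le x}b(p)\log p=\frac{2\pi}{3}\sum_{n\le x}b(n)+O\big(x^{3/4}\LL^{-1}\log\LL\big).
\end{equation}
\end{lemma}

{\bf Proof:} We use Proposition 2.1 of \cite{FI} with $D=x^{0.7}$, $\Delta=x^{0.02}$, $\delta=\LL^B$ and $P=3$. For a non-negative sequence $b$ with $\sum_{n\le x}b(n)\asymp x^{3/4}$, it gives \eqref{asp} with the constant $\prod_p(1-g(p))(1-1/p)^{-1}$, uniformly in the sequence. Its hypotheses are \eqref{I}, \eqref{II}, the bounds
\begin{gather*}
 \LL^2\sum_{n\le\sqrt x}b(n)+x^{1/3}\Big(\sum_{n\le x}b(n)^2\Big)^{1/2}\ll x^{3/4},\\
 \sum_{n\le x,\ d\mid n}b(n)\ll d^{-1}\tau(d)^8x^{3/4}\qquad(d\le x^{1/3}),
\end{gather*}
and the conditions $0\le g(p^2)\le g(p)<1$, $g(p)\ll p^{-1}$, $g(p^2)\ll p^{-2}$ and $\sum_{p\le t}g(p)=\log\log t+c+O((\log t)^{-10})$.

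The two bounds are clear for any sequence between $a$ and $3a$. Since $g(p)=\rho(p)/(p+1)$, the conditions on $g$ hold, and the product equals $4\zeta(2)/\pi=2\pi/3$. It remains to apply the proposition to $2a\pm\re b$ and $2a\pm\im b$. $\square$

The following is Proposition 14.1 of \cite{FI}. (The cases where a variable takes only the value $1$ are trivial.)

\begin{lemma}\label{L5}
Let $b_{rs}$ be supported on $U<r\le2U$, $V<s\le2V$, $(r,2s)=1$. Then
\[
 \sum_{\substack{D<d\le2D\\ 2\nmid d}}\ \sum_{h\bmod d}\Big|\sum_{\bar rs\equiv h\ (d)}b_{rs}\js rd\Big|^2
 \ll\Xi\sum_{r,s}\tau(r)|b_{rs}|^2,
\]
where
\[
 \Xi=D+\frac{UV}{D^{1/2}}+D^{1/3}(UV)^{2/3}\log^4(8UV)+(U+V)^{1/12}(UV)^{11/12+\varepsilon}.\quad\square
\]
\end{lemma}

We need two more known facts. Let $\mu_G$ be the M\"obius function on primary numbers. The first is the Siegel--Walfisz theorem for $\mathbb Z[i]$, which comes from the zero-free region for Hecke $L$-functions (see \cite{FI}, Section 16). If $z$ runs over the primary numbers in a convex subset of the disc $|z|^2\le T$ and in a class modulo $k\le(\log T)^A$, then
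\begin{equation}\label{SW}
 \sum_z\mu_G(z)\ll T(\log T)^{-A}.
\end{equation}
The second concerns the Jacobi--Kubota symbol $[r+is]=i^{(r-1)/2}\js{s}{|r|}$. For coefficients bounded by $1$ and supported on primary numbers, we have (\cite{FI}, Sections 20 and 21)
\begin{equation}\label{JK}
 \sum_{|w|^2\le U}\ \sum_{|z|^2\le V}b_wb'_z[wz]\ll(U+V)^{1/12}(UV)^{11/12+\varepsilon}.
\end{equation}

\begin{lemma}\label{L6}
Let $x^{0.33}\le N\le x^{1/2}$. Let $z=r+is$ run over the normalized numbers in a convex subset $\mathcal K$ of the disc $|z|^2\le2N$ and in a class modulo $k\le\LL^A$. Then
\[
 \sum_z\gamma(|z|^2)\ll N\LL^{-A},\qquad \sum_z\gamma(|z|^2)\js sr\ll N\LL^{-A}.
\]
\end{lemma}

{\bf Proof:} We may assume that $8\mid k$ and that $\mathcal K$ lies in the half-plane $r>0$. Changing the sign of $z$ if necessary, we reduce to sums over a class of primary numbers, with $[z]$ in place of the Jacobi symbol. Convolutions below are taken over primary numbers. We have
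\[
 \gamma(|z|^2)=\sum_{\substack{wy=z,\ |w|^2\le E\\ (|w|^2,|y|^2)=1}}\mu^2(|w|^2)\,\mu(|y|^2).
\]
Write $\mu(|y|^2)$, restricted by the coprimality condition, as $(h_w*\mu_G)(y)$. The Euler factors show that $|h_w|\le1$, and that $h_w(y)=0$ if some $p\nmid|w|^2$ divides $|y|^2$ exactly once. Hence $\sum_y|h_w(y)||y|^{-3/2}\ll\tau(|w|^2)$, and restricting $h_w$ to norms up to $N^{1/30}$ costs $O(N^{1-1/120}\LL^2)$. As $E\le N^{10/11}$, we may therefore replace $\gamma(|z|^2)$ by $(\lambda*\mu_G)(z)$, where $\lambda$ is divisor-bounded and supported on norms up to $N^{19/20}$. The first estimate now follows from \eqref{SW}.

For the second put $U=N^{1/40}$. Let $\lambda_1,\mu_1$ be the parts of $\lambda,\mu_G$ supported on norms up to $U$, and $\lambda_2,\mu_2$ the remaining parts. Vaughan's identity gives
\[
 \lambda*\mu_G=\lambda_2*\mu_G+\mu_2*(\lambda_1*\mu_2*1)-(\lambda_1*\mu_1*\mu_1)*1+2\lambda_1*\mu_1 .
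\]
The last term is trivial.

The first two terms give $O(\LL)$ bilinear sums. In each the variables lie in discs of area $O(N/U)$, and the product of the two areas is $O(N)$. Cut each disc into $O(K^2)$ equal squares, and each variable into classes modulo $k$. If all products from a pair of squares lie in $\mathcal K$, then \eqref{JK} saves a power of $N$. If only some do, all lie within $O(\sqrt N/K)$ of the boundary of $\mathcal K$. Such pairs contribute $O(N\LL^CK^{-1/2})$ by Cauchy's inequality, which is admissible for large $K$.

In the third term we sum $[z]$ over multiples of some $w$ with $|w|^2\le U^3$. These fill at most $k_1^2$ classes modulo $k_1=k|w|^2$. Fix a class and $r$. By the P\'olya--Vinogradov inequality the sum over $s$ is $O(N^{1/4+\varepsilon})$, unless the part of $|r|$ coprime to $k_1$ is a square. There are $O(N^{1/4+\varepsilon})$ exceptional $r$. So this term contributes $O(U^9N^{3/4+\varepsilon})=O(N^{39/40+\varepsilon})$. $\square$

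We now come to the linear sums twisted by an additive character. It is essential that the moduli may exceed $X^{1/2}$.

\begin{lemma}\label{L7}
Let $x^{1/2}\le X\le x$ and let $H$ be a sufficiently large power of $[\LL]$. For each primitive $w$ with $|w|^2\le HX^{1/2}$, let $t_w\le X$, let $\ell_w$ be a real linear combination of $u,v,v^2$, and put
\[
 \Sigma_w=\sum_{\substack{u^2+v^4\le t_w\\ \bar w\,\mid\,u+iv^2}}e\big(\theta(u^2+v^4)+\ell_w(u,v)\big).
\]
If $\sum_w|\Sigma_w|\ge X^{3/4}/H$, then $\|q\theta\|\le H^C/X$ for some $q\le H^C$.
\end{lemma}

{\bf Proof:} Write $Z=X^{1/4}$ and $m=|w|^2$. The divisibility condition reads $u\equiv\nu v^2\pmod m$, where $\nu$ depends on $w$ and $\nu^2\equiv-1\pmod m$. Trivially $\Sigma_w\ll HZ^3/m$. Hence the set $\mathcal W$ of those $w$ with $|\Sigma_w|\ge Z^3/(H^2m)$ satisfies
\begin{equation}\label{W}
 \sum_{w\in\mathcal W}|w|^{-2}\gg H^{-2}.
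\end{equation}
Let $T$ be a power of $H$, to be chosen later. Put $P=HT$, $V=Z/P^3$ and
\[
 \mathcal P_w=\{\langle u_0,v_0\rangle:\ |u_0|\le V^2,\ 1\le v_0\le V,\ u_0\equiv\nu v_0^2 \!\!\pmod m\}.
\]

First we show that $\#\mathcal P_w\gg V^3/m$. This is clear for $m\le2V^2$. For larger $m$ we must count the $v_0\le V$ with $\|\nu v_0^2/m\|\le V^2/m$, and $V^2/m\ge\LL^{-O(1)}$. If there were fewer than $V^3/m$ of them, the Erd\H os--Tur\'an inequality and Lemma~\ref{L1} would give $q\nu\equiv l\pmod m$ with $q,|l|\le\LL^{O(1)}$. Then $m\mid q^2+l^2$, which is impossible.

Next we show that for $w\in\mathcal W$ and $\langle u_0,v_0\rangle\in\mathcal P_w$,
\begin{equation}\label{par}
 \|qs^4\theta(u_0^2+v_0^4)\|\le H^{C_0}T^{-4}\qquad\text{for some } q\le H^{C_0},\ 1\le s\le P,
\end{equation}
where the integer $C_0$ does not depend on the choice of $T$. Split the integers $|v|\le Z$ into progressions of difference $v_0$, each with between $P^2$ and $2P^2$ terms. If one of them starts at $v_1$, use Dirichlet's theorem to find $s\le P$ with $\|2\nu v_1v_0s/m\|\le1/P$. Split it further into progressions of difference $sv_0$, each with between $T$ and $2T$ terms. If one of these starts at $v_2=v_1+lv_0$, then
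\[
 2\nu v_2v_0s\equiv2\nu v_1v_0s+2u_0ls\equiv c\pmod m,\qquad |c|\le\frac mP+4P^3V^2\ll\frac{Z^2}{T}.
\]
The solutions of $u\equiv\nu v^2\pmod m$ with $v$ in this progression are therefore partitioned into the parabolas
\[
 u=u_2+cj+u_0s^2j^2,\qquad v=v_2+sv_0j\qquad(j=0,1,\dots),
\]
indexed by $u_2\equiv\nu v_2^2\pmod m$. Along each of them $u-u_2\ll Z^2$. So in total only $O(HZ^3/(mT))$ parabolas meet the range of $\Sigma_w$, and each meets it in at most two intervals of $j$. On one of these intervals the sum is $\gg T/H^3$. The phase there is a quartic in $j$ with leading coefficient $s^4\theta(u_0^2+v_0^4)$, and Lemma~\ref{L1} gives \eqref{par}.

A pair belongs to $\mathcal P_w$ for $O(\tau(u_0^2+v_0^4)^2)$ values of $w$. By \eqref{W}, Cauchy's inequality and Lemma~\ref{L2}, the number of pairs satisfying \eqref{par} is $\gg V^3H^{-5}$. Thus for some fixed $q,s,v_0$ the inequality \eqref{par} holds for a proportion $\gg H^{-C_0-6}T^{-1}$ of the integers $|u_0|\le V^2$. Take $T=H^{C_0+3}$, so that this proportion is much larger than $H^{C_0}T^{-4}$. Lemma~\ref{L1}(i) with $k=2$ yields $\|q'qs^4\theta\|\le H^CV^{-4}$ for some $q'\le H^C$. Since $V^4=X/P^{12}$, the lemma follows. $\square$

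\section{Proof of Theorem~\ref{T4}.}

\paragraph{Beginning.}

Let $x^{0.28}\le N\le x^{1/2}$, $M=x/N$ and $L=Y/\sqrt N$. For coefficients $|\beta_z|\le\tau(|z|^2)$, supported on primitive $z$ with $N<|z|^2\le2N$, put
\[
 \mathcal F(\alpha)=\sum_{0<|w|^2\le M}\Big|\sum_z\beta_z\,\mathfrak z(\im\bar wz)\,e(\alpha|wz|^2)\Big| .
\]
The terms correspond to factorizations $u+iv^2=\bar wz$, so Lemma~\ref{L2}(ii) applies to them. We shall prove that for every $A$ there is $B$ such that
\begin{equation}\label{F}
 \mathcal F(\alpha)\ll x^{3/4}\LL^{-A}\qquad\text{for}\quad N\le x^{1/2}\LL^{-B}
\end{equation}
in each of the following cases.
\begin{itemize}
\item[(a)] $|\beta_z|\le1$ and $\alpha\notin\mathfrak M(\LL^B)$.
\item[(b)] $\alpha=0$, $N\ge x^{0.33}$, and $\beta_z$ is $\gamma(|z|^2)$ restricted to the normalized $z$ whose norm lies in a given interval and which belong to a given class modulo $k$, where $8\mid k$ and $k\le\LL^A$.
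\end{itemize}

By a {\it pair} we now mean two primitive numbers $z_j=r_j+is_j$ with norms in $(N,2N]$ and
\[
 \Delta=r_1s_2-r_2s_1\ne0 .
\]
We have $|\Delta|\le2N$, and $\Delta$ together with one of the $z_j$ leaves $O(1)$ choices for the other. By primitivity, $z_2\equiv\omega z_1\pmod\Delta$ for a rational integer $\omega$ coprime to $\Delta$. For $\vv=\langle v_1,v_2\rangle$, the system $\im\bar wz_j=v_j^2$ has the unique solution
\[
 w(\vv)=(v_2^2z_1-v_1^2z_2)/\Delta .
\]
The conditions $w(\vv)\in\mathbb Z[i]$ and $|w(\vv)|^2\le M$ define the sets
\[
 \mathcal B=\{\vv\in\mathbb Z^2: v_2^2\equiv\omega v_1^2\!\!\pmod\Delta\},\qquad
 \mathcal R=\{\vv\in\mathbb R^2:|w(\vv)|^2\le M\}.
\]
Cauchy's inequality gives
\begin{equation}\label{CS}
 \mathcal F(\alpha)^2\ll M\Big|\sum_{\text{pairs}}\beta_{z_1}\bar\beta_{z_2}\,\mathcal C(\alpha)\Big|+Mx^{3/4+\varepsilon},
\end{equation}
where
\[
 \mathcal C(\alpha)=\sum_{\mathbf 0\ne\vv\in\mathcal B\cap\mathcal R}e\big(\alpha(|z_1|^2-|z_2|^2)|w(\vv)|^2\big).
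\]
The last term in \eqref{CS} comes from $z_1=\pm z_2$ and is admissible. So we must bound the sum over pairs by $NY^2\LL^{-2A}$.

\paragraph{The reduction to lattices.}

On $\mathcal R$ we have $|v_j|\le2Y$. With $\varrho^2=|z_2/z_1|$, $\varrho>0$, we also have
\[
 (|v_2|-\varrho|v_1|)^2\le|v_2^2-\varrho^2v_1^2|\le Y^2|\Delta|/N .
\]
Thus $\mathcal R$ is covered by two parallelograms centred at the origin, of area
\begin{equation}\label{area}
 \ll Y^2(|\Delta|/N)^{1/2}.
\end{equation}

Let $\mathcal E$ be a set of non-zero integer vectors in $[-U,U]^2$, where $x^{1/100}\le U\le x$. We claim that
\begin{equation}\label{count}
 \sum_{\text{pairs}}\#(\mathcal E\cap\mathcal B)\ll NU(\#\mathcal E)^{1/2}\LL^C .
\end{equation}
Indeed, $w(\vv)\ne0$, and by symmetry we may assume that its real part is non-zero. Then $\Delta$ divides $v_2^2r_1-v_1^2r_2\ne0$. Write $\langle r_1,r_2\rangle=l\mathbf r$, where $\mathbf r$ has coprime components and $l\ll\sqrt N/|\mathbf r|$. Given $r_1,r_2,\Delta$, there are $O(\sqrt N/|\mathbf r|)$ choices for $s_1,s_2$. Summing the divisor function over $\vv$ by Cauchy's inequality and Lemma~\ref{L2}(i), and then over $l$, we get the bound $NU(\#\mathcal E)^{1/2}\LL^C\sum_{\mathbf r}|\mathbf r|^{-2}$. This proves \eqref{count}. In particular, the vectors with $(v_1,v_2)>K$ contribute $O(NU^2K^{-1/2}\LL^C)$.

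Call a pair {\it good} if $|\Delta|\ge N/H$, $\tau(\Delta)\le H$, no $f>H$ satisfies $f^2\mid\Delta$, and all non-zero vectors of $\mathcal B$ are longer than $\sqrt N/H$. By \eqref{count}, there are $O(N^2\LL^C/H)$ bad pairs. H\"older's inequality then gives
\begin{equation}\label{bad1}
 \sum_{\text{bad pairs}}\tau(\Delta)\,Y^2(N|\Delta|)^{-1/2}\ll NY^2\LL^CH^{-1/3}.
\end{equation}

If $\vv\in\mathcal B$ and $(v_1,v_2)=l$, then $\vv/l$ is a primitive point of one of $O(\tau(\Delta))$ lattices of index $|\Delta|/(\Delta,l^2)$. They correspond to the square roots of $\omega$ to this modulus. A symmetric convex set of area $\Omega$ contains $O(1+\Omega/I)$ primitive points of a lattice of index $I$. So, by \eqref{area}, each $l$ contributes $O(\tau(\Delta)Y^2(N|\Delta|)^{-1/2})$ to $\mathcal C(0)$. Using \eqref{bad1} for $l\le H^{1/6}$ and \eqref{count} for larger $l$, we find
\begin{equation}\label{bad2}
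 \sum_{\text{bad pairs}}\mathcal C(0)\ll NY^2\LL^CH^{-1/12}.
\end{equation}

For a good pair there is a decomposition
\begin{equation}\label{lat}
 1_{\mathcal B}=\sum\pm1_\Lambda,\qquad\Delta\mathbb Z^2\subset\Lambda\subset\mathcal B,
\end{equation}
with at most $H^C$ terms, each $\Lambda$ being a lattice. To see this, note that $\mathcal B$ modulo $\Delta$ is the disjoint union of the sets of generators of the cyclic groups contained in it. By M\"obius inversion, each such set is a signed sum of at most $\tau(\Delta)$ subgroups. A cyclic group of order $k=|\Delta|/l$ is generated by $l\vv'$, where $\vv'$ is a point of the projective line modulo $k$. It lies in $\mathcal B$ exactly when $\vv'$ satisfies the defining congruence modulo $k/(k,l)$. Since $(k,l)\le H$, there are $O(\tau(\Delta)H^2)$ such points for each $k$.

\paragraph{The estimation of $\mathcal F(\alpha)$ in case (a).}

Suppose that $\mathcal F(\alpha)>x^{3/4}\LL^{-A}$. Take $H$ large in terms of $A$, and $B$ large in terms of the exponent of $H$. Then $L\ge\LL^{B/2}$ exceeds all the powers $H^C$ below. We shall show that $\alpha\in\mathfrak M(H^C)$.

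By \eqref{CS} and \eqref{bad2}, the sum of $|\mathcal C(\alpha)|$ over good pairs is at least $N^2L^2/H$. Each term is at most $H^CL^2$ by \eqref{lat}. Hence at least $N^2H^{-C}$ good pairs have a lattice $\Lambda$ in \eqref{lat} with
\[
 \Big|\sum_{\vv\in\Lambda\cap\mathcal R}e\big(\alpha(|z_1|^2-|z_2|^2)|w(\vv)|^2\big)\Big|\ge L^2H^{-C}.
\]
Let $\vv_0$ be a shortest non-zero vector of $\Lambda$, and put $w=w(\vv_0)$. The sum has $O(1+Y^2/|\vv_0|^2)$ terms, so $\sqrt N/H<|\vv_0|\le H^C\sqrt N$. The terms lie on $O(HL)$ lines parallel to $\vv_0$, each of which meets $\mathcal R$ in at most two intervals, containing $O(HL)$ lattice points. Along these lines the phase is a quartic with leading coefficient $\alpha(|z_1|^2-|z_2|^2)|w|^2$. Lemma~\ref{L1} gives
\begin{equation}\label{short}
 \big\|q\alpha(|wz_1|^2-|wz_2|^2)\big\|\le H^CL^{-4},\qquad q\le H^C .
\end{equation}

We may take $q$ to be the same for all our pairs. By \eqref{count}, we may also assume that the greatest common divisor of the components of $\vv_0$ is at most $H^C$. The numbers $\im\bar wz_j$ are the squares of these components. So, writing $w=fw'$ with $w'$ primitive, we have
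\begin{equation}\label{size}
 1\le f\le H^C,\qquad H^{-C}N\le|w|^2\le H^CN .
\end{equation}

For any $w$ satisfying \eqref{size} define
\[
 Z_w(\theta)=\sum_{|z|^2\le2N}\mathfrak z(\im\bar wz)\,e(\theta|wz|^2),
\]
where $z$ runs over all Gaussian integers in the disc. At most $H^C\sqrt N$ squares occur here, each for at most $H^C$ values of $z$. Thus $|Z_w(\theta)|\le H^C\sqrt N$.

The Fej\'er kernel
\[
 \Phi_J(\theta)=\sum_{|j|<J}(1-|j|/J)\,e(j\theta)
\]
is non-negative, and it is $\gg J$ for $\|\theta\|\le1/(2J)$. We have found $N^2H^{-C}$ triples $w,z_1,z_2$ satisfying \eqref{short}. Therefore, with $J=[L^4H^{-C}]$,
\[
 \sum_{|j|<J}\Big(1-\frac{|j|}J\Big)\sum_w|Z_w(jq\alpha)|^2\ge JN^2H^{-C}.
\]
It follows that
\[
 \sum_w|Z_w(jq\alpha)|\ge N^{3/2}H^{-C}
\]
for at least $JH^{-C}$ integers $1\le j\le J$.

For each such $j$ we may fix $f$, losing a factor $H^C$. Put $z'=fz$, so that $\bar w'z'=u+iv^2$, and detect $f\mid z'$ by additive characters. These are linear in $u$ and $v^2$. Hence Lemma~\ref{L7} applies, with $X=H^CN^2$ and a power of $H$ in place of $H$. It gives $\|q'jq\alpha\|\le H^CN^{-2}$ for some $q'\le H^C$. One value of $q'$ serves for at least $JH^{-C}$ values of $j$. By Lemma~\ref{L1}(ii), some $q''\le H^C$ satisfies
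\[
 \|q''\alpha\|\le\frac{H^C}{N^2L^4}=\frac{H^C}{x}.
\]
This proves \eqref{F} in case (a).

\paragraph{The estimation of $\mathcal F(0)$ in case (b).}

Take $K$ large in terms of $A$, then $H$, and finally $B$. By Lemma~\ref{L2} we may remove from $\mathcal F(0)$ the $z$ with $\tau(|z|^2)>K$. After this we apply \eqref{CS}.

Now $z_1\equiv z_2\pmod8$, so $8\mid\Delta$ and $\omega\equiv1\pmod8$. The congruence $v_2^2\equiv\omega v_1^2$ has $j2^j$ solutions modulo $2^j$. Modulo an odd $p^j$ it has $p^j(1+j(1-1/p))$ or $p^{2[j/2]}$ solutions, according as $\omega$ is or is not a square modulo $p$. Hence $\mathcal B$ has density $\sigma/|\Delta|$, where
\begin{equation}\label{sigma}
 \sigma=\operatorname{ord}_2(\Delta)\sum_{d\mid\Delta,\ 2\nmid d}\frac{\varphi(d)}d\js\omega d\le\tau(\Delta).
\end{equation}
For a good pair, apply Davenport's lemma \cite{Dav} to each lattice in \eqref{lat}, in the coordinates given by a reduced basis. The projections of $\mathcal R$ have length $O(HL)$ in these coordinates, so
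\[
 \mathcal C(0)=\sigma\,\frac{\operatorname{area}\mathcal R}{|\Delta|}+O(H^CL).
\]
By \eqref{area}, \eqref{bad1} and \eqref{bad2}, we may replace $\mathcal C(0)$ by this main term for all pairs. The total error is
\[
 \ll K^2NY^2\big(\LL^CH^{-1/12}+H^CL^{-1}\big),
\]
which is admissible.

Next we restore the removed $z$, and delete from $\mathcal R$ the part where $\min|v_j|<Y/K$. Summing first over the pairs with a given $\Delta$, we see that each step costs $O(NY^2\LL^C/K)$. The remaining area, divided by $|\Delta|$, equals
\[
 \int_{\zeta\in\mathbb C,\ |\zeta|^2\le M}\phi(\im\bar\zeta z_1)\,\phi(\im\bar\zeta z_2)\,d^2\zeta,
\]
where $\phi(t)=t^{-1/2}$ for $t\ge Y^2/K^2$ and $\phi(t)=0$ otherwise. The function $\phi$ is a superposition of indicators of intervals, with total mass $K/Y$. As $M/Y^2=Y^2/N$, it suffices to bound $\sum\beta'_{z_1}\beta''_{z_2}\sigma$ by $N^2\LL^{-A'}$ for every $A'$, where $\beta',\beta''$ are restrictions of $\beta$ to strips.

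The factor $\operatorname{ord}_2(\Delta)$ counts the $j\ge1$ with $2^j\mid\Delta$. The terms where $2^j$ exceeds a large power of $\LL$ are negligible, and in the others we split $z_1,z_2$ into classes modulo $2^j$. So it remains to prove that
\begin{equation}\label{Tsum}
 \sum_{\text{pairs}}\beta'_{z_1}\beta''_{z_2}\sum_{d\mid\Delta,\ 2\nmid d}\frac{\varphi(d)}d\js\omega d\ll N^2\LL^{-A'}
\end{equation}
for every $A'$, where $\beta',\beta''$ are further restricted to classes to a modulus $\LL^{O(1)}$. Choose a new $K$, large in terms of $A'$. As in \cite{FI}, Sections 15--17, we consider three ranges of $d$.

{\it The range $d\le K$.} Fix $d$ and $z_2$. The condition $d\mid\Delta$ and the symbol depend only on $z_1$ modulo $d$. Since an annulus is a difference of two discs, the first estimate of Lemma~\ref{L6} applies and saves any power of $\LL$.

{\it The range $K<d\le N/K$.} If $d\mid\Delta$, then $(r_1,d)=(r_2,d)=l$, say. Write $r_j=lr_j'$ and $d=ld'$. The divisibility condition becomes $\overline{r_1'}s_1\equiv\overline{r_2'}s_2\pmod{d'}$. From $s_2\equiv\omega s_1\pmod l$ and $r_2'\equiv\omega r_1'\pmod{d'}$ we get
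\begin{equation}\label{sym}
 \js\omega d=\js{s_1s_2}{l}\js{r_1'r_2'}{d'}.
\end{equation}
Including the terms $z_1=z_2$ costs $O(N^2\LL^C/K)$. The sum is then bounded by
\[
 \sum_{2\nmid l}\ \sum_{\substack{K<ld'\le N/K\\ 2\nmid d'}}\ \sum_{h\bmod d'}
 \Big|\sum_{\bar rs\equiv h\ (d')}\beta'_{lr+is}\js sl\js r{d'}\Big|^2
\]
plus the same expression with $\beta''$. Separate the signs of $s$ and apply Lemma~\ref{L5} to dyadic ranges. Here $U\ll\sqrt N/l$, $V\ll\sqrt N$ and $K/l\ll D\ll N/K$, so $\Xi\ll NK^{-1/3}\LL^4$. The total is
\[
 \ll NK^{-1/3}\LL^C\sum_z\tau(\re z)^2|\beta_z|^2\ll N^2K^{-1/3}\LL^C .
\]

{\it The range $d>N/K$.} Let $\Delta_0$ be the odd part of $|\Delta|$, and use \eqref{sym} with $d=\Delta_0$. Then $l=(r_1,r_2)$, and $r_1',r_2'$ are positive, coprime and congruent modulo $8$. By quadratic reciprocity,
\[
 \js{r_1'r_2'}{d'}=\js{r_1's_2-r_2's_1}{r_1'r_2'}=\js{-r_2's_1}{r_1'}\js{r_1's_2}{r_2'}=\js{s_1}{r_1'}\js{s_2}{r_2'}.
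\]
Hence $\js{\omega}{\Delta_0}=\js{s_1}{r_1}\js{s_2}{r_2}$. For $d$ in our range write $|\Delta|=dm$, so that $m\le2K$, and let $m_0$ be the odd part of $m$. Then
\[
 \js\omega d=\js{s_1}{r_1}\js{s_2}{r_2}\js\omega{m_0}.
\]
Expand $\varphi(d)/d=\sum_{f\mid d}\mu(f)/f$. The terms $f>K$ contribute $O(N^2\LL^C/K)$. Fix $z_2$, $m$ and $f\le K$. The conditions $mf\mid\Delta$, $2\nmid\Delta/m$ and the symbol $\js\omega{m_0}$ depend only on $z_1$ modulo $2mf$. The condition $|\Delta|>mN/K$ restricts $z_1$ to two half-planes. So the second estimate of Lemma~\ref{L6} applies.

This proves \eqref{Tsum}, and with it \eqref{F} in case (b).

\paragraph{The minor arcs.}

A primitive Gaussian integer of norm $mn$ has, up to units, exactly one divisor of norm $n$. Therefore
\begin{equation}\label{fac}
 a(mn)=\sum_{|w|^2=m}\ \sum_{|z|^2=n}\mathfrak z(\im\bar wz),
\end{equation}
where $w,z$ are primitive and coprime, and $z$ is taken from a fixed system of representatives modulo units. For odd $n$ we take $z$ normalized. If $(m,n)=1$, the coprimality of $w$ and $z$ is automatic.

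Consider a sum
\begin{equation}\label{gen}
 \sum_m\Big|\sum_{N<n\le2N,\ mn\le t}\gamma_n\,a(mn)\,e(\alpha mn)\Big|,\qquad|\gamma_n|\le\tau(n),\quad t\le x,
\end{equation}
with or without the condition $(m,n)=1$. Insert \eqref{fac}. Remove the coprimality condition by M\"obius inversion, over $f\mid(m,n)$ in the first case and over common divisors $y$ of $w,z$ in the second. Keep only the terms with $f\le H$, respectively $|y|^2\le H$. Cut $(N,2N]$ into $H$ equal intervals, and in the condition $mn\le t$ replace $n$ by the left end of its interval. By Lemma~\ref{L2}, these changes cost $O(x^{3/4}\LL^CH^{-1/4})$. What remains is bounded by $O(H^2)$ sums $\mathcal F(\alpha)$.

At the same cost we may assume that $|\gamma_n|\le H$. By case (a), for every $A$ there is $B_1$ such that \eqref{gen} is $O(x^{3/4}\LL^{-A-1})$ whenever $x^{0.28}\le N\le x^{1/2}\LL^{-B_1}$ and $\alpha\notin\mathfrak M(\LL^{B_1})$.

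We deduce that for every $A$ there is $B$ such that
\begin{equation}\label{min}
 \sum_{d\le x^{0.71}}\Big|\sum_{n\le t,\ d\mid n}a(n)e(\alpha n)\Big|\ll x^{3/4}\LL^{-A}\qquad(t\le x,\ \alpha\notin\mathfrak M(\LL^B)).
\end{equation}
For $d>x^{1/2}\LL^{B_1}$, the terms with $n/d\le x^{0.28}$ have $n\le x^{0.99}$ and are negligible. The others form $O(\LL)$ sums \eqref{gen}. For smaller $d$, we express the condition $d\mid u^2+v^4$ through the primitive divisors $\bar w$ of $u+iv^2$ of norm $d$. We detect $(u,v)=1$ by M\"obius inversion, truncate at $f\le H$ by Lemma~\ref{L2}, and detect $f\mid u$, $f\mid v$ by additive characters. Lemma~\ref{L7}, with $X=x$ and a larger $H$, then gives \eqref{min}.

Since $\sum_{d\le x}g(d)\ll\LL$, the sequence $b(n)=a(n)e(\alpha n)$ satisfies \eqref{I} and \eqref{II} for $\alpha\notin\mathfrak M(Q)$, provided $B$ is large. Also $\sum_{n\le x}b(n)\ll x^{3/4}\LL^{-1}$.

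\paragraph{The end of the proof.}

Let $\alpha=h/q+\theta\in\mathfrak M(Q)$ and $G=G(h,q)$. Put $b(n)=a(n)\psi(n)e(\theta n)$, where
\[
 \psi(n)=G+\big(e(hn/q)-G\big)1_{(n,q)=1}.
\]
Then $|\psi|\le1$, and $b(p)=a(p)e(\alpha p)$ for $p\nmid q$. Apply Lemma~\ref{L3} with modulus $1$ to the first part of $\psi$, and with modulus $q$ to the second. The second part gives nothing when $(d,q)>1$, and otherwise its main terms cancel by the definition of $G$. So for every $A$,
\[
 \sum_{d\le x^{0.71}}\Big|\sum_{n\le t,\ d\mid n}a(n)\psi(n)-g(d)\,G\,\frac{24\kappa}{\pi^2}t^{3/4}\Big|\ll x^{3/4}\LL^{-A}.
\]
Partial summation gives \eqref{I}, and also
\[
 \frac{2\pi}3\sum_{n\le x}b(n)=S^*(\alpha)+O(x^{3/4}\LL^{-1}).
\]

We transform the sum in \eqref{II} as we did \eqref{gen}, but with $H$ large in terms of $B$. On each short interval of $n$ and each class of $z$ modulo $8fq$, the factor $\psi(mn)e(\theta mn)$ is a function of $m$ alone, up to an error $O(Q/H)$. We are left with $\LL^{O(1)}$ sums $\mathcal F(0)$ of type (b). Hence \eqref{II} holds for $N\le x^{1/2}\LL^{-B'}$, where $B'$ depends only on $B$.

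The case $\alpha=0$ shows that $a$ itself satisfies \eqref{I} and \eqref{II}. Lemma~\ref{L4} now gives Theorem~\ref{T4} on both sets of arcs. $\square$

\section{Proof of Theorems~\ref{T1}, \ref{T2} and \ref{T3}.}

\paragraph{The large values of $S(\alpha)$.}

Let $0<\delta\le1$. Let $\alpha_1,\dots,\alpha_R$ be $1/x$-spaced modulo $1$, with $|S(\alpha_j)|\ge\delta x^{3/4}$. We shall prove that, for an absolute constant $c>0$ and every $A$,
\begin{equation}\label{LV}
 R\ll\delta^{-4+c}\LL^C,\qquad\text{and}\qquad R\ll\delta^{-2}\LL^\varepsilon\quad\text{if }\ \delta\ge\LL^{-A}.
\end{equation}

Let $W\ge0$ be finitely supported, with $W(p)\ge p^{1/4}a(p)\log p$ for $p\le x$, and put $\widehat W(\alpha)=\sum W(n)e(\alpha n)$. By \eqref{FI} we have $\sum_{p\le x}p^{-1/4}a(p)\log p\ll x^{1/2}$. Sum the $S(\alpha_j)$ with suitable unimodular coefficients and apply Cauchy's inequality in $p$. This gives
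\begin{equation}\label{HM}
 \delta^2R^2x\ll\sum_{i,j}|\widehat W(\alpha_i-\alpha_j)|.
\end{equation}
The sum $P(n)=\sum_je(n\alpha_j)$ satisfies $|P(n)|\le R$, and $\sum_{|n|\le x}|P(n)|^2\ll xR$ by the large sieve. So for $b_n\ge0$ and fixed $l\ge2$, H\"older's inequality yields
\begin{equation}\label{Hol}
 \sum_{|n|\le x}b_n|P(n)|^2\ll xR^{1+1/l}\Big(\frac1x\sum_{|n|\le x}b_n^l\Big)^{1/l}.
\end{equation}

For the first bound in \eqref{LV}, take $\widehat W=Y\LL f_2f_4$, where
\[
 f_2(\alpha)=\sum_{|u|\le Y^2}e(\alpha u^2),\qquad f_4(\alpha)=\sum_{|v|\le Y}e(\alpha v^4).
\]
By Lemma~\ref{L1}, for each $i$ there are $O(\eta^{-C})$ values of $j$ with $|f_4(\alpha_i-\alpha_j)|\ge\eta Y$. Choosing $\eta$ to be a small negative power of $R$, we get
\[
 \sum_{i,j}|f_4(\alpha_i-\alpha_j)|^2\ll Y^2R^{2-2/l}
\]
for some absolute constant $l$. If $R\le x^{1/2}$, then \eqref{Hol} gives
\[
 \sum_{i,j}|f_2(\alpha_i-\alpha_j)|^2\ll Y^2R^2+\sum_{0<|n|\le x}\tau(n)|P(n)|^2\ll xR^{1+1/l}\LL^C .
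\]
From \eqref{HM} and Cauchy's inequality, $R^{1+1/l}\ll\delta^{-4}\LL^C$. If $R>x^{1/2}$, we apply this to $[x^{1/2}]$ of the points and find that $\delta\ll x^{-(1+1/l)/8}\LL^C$. In this case the large sieve bound $R\ll\delta^{-2}x^{1/4+\varepsilon}$ suffices.

For the second bound, put $P_0=x^{1/(\log\LL)^2}$. Let $a_0(n)$ be $a(n)$ restricted to the $n\le x$ with no prime factor below $P_0$, and take $W(n)=\LL n^{1/4}a_0(n)$. The primes below $P_0$ have no effect on \eqref{HM}, since $\delta\ge\LL^{-A}$. We use the fundamental lemma of the sieve (\cite{IK}, Lemma 6.3) with level $x^{1/2}$, bounding the remainders by Lemma~\ref{L3}. Its relative error is smaller than any power of $\LL^{-1}$. Let $Q$ be a power of $\LL$, large in terms of $A$.

Outside $\mathfrak M(Q)$, replace the sifting condition by the upper bound sieve weights. Then \eqref{min} and partial summation give $\widehat W\ll x\LL^{-3A}$. For $q\le Q$, the sieve gives the same main term in all classes of $u,v$ modulo $q$ with $(u^2+v^4,q)=1$. Hence, for every $A'$,
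\[
 \sum_{n\le t}a_0(n)e(hn/q)=G(h,q)\frac{24\kappa}{\pi^2}t^{3/4}\prod_{p<P_0}(1-g(p))+O(x^{3/4}\LL^{-A'}).
\]
We show below that $G(h,q)\ll q^{-1+\varepsilon}$. So on $\mathfrak M(Q)$,
\[
 \widehat W(h/q+\theta)\ll\frac{x\LL^\varepsilon}{q(1+x|\theta|)}+x\LL^{-3A}.
\]
Thus for all $\alpha$,
\[
 \widehat W(\alpha)\ll x\LL^{-3A}+\LL^\varepsilon\sum_{2\le2^m\le4Q}\ \sum_{q\le Q}\frac1q\sum_{h\bmod q}\Phi_{[x/2^m]}(\alpha-h/q).
\]
Insert this in \eqref{HM} and expand the kernels. Each $m$ gives at most $\sum_{|n|\le x}b_n|P(n)|^2$, where $b_n$ counts the $q\le Q$ dividing $n$. For each fixed $l$, the mean of $b_n^l$ is bounded by a power of $\log Q$. We already know that $R\le\LL^{O(1)}$. So \eqref{Hol} with large $l$ gives $\delta^2R^2\ll R^2\LL^{-3A}+R\LL^\varepsilon$, and \eqref{LV} follows.

\paragraph{The singular series.}

The sums $G(h,q)$ factor by the Chinese remainder theorem, and $\Psi_k(q,n)$ is multiplicative in $q$. Put $p^*=p$ for odd $p$, and $2^*=16$. If $p\nmid u^2+v^4$, then one of $u,v$ is a unit modulo $p$. By Hensel's lemma, $G(h,p^j)=0$ for $p^j>p^*$ and $p\nmid h$.

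Modulo $p$, the complete sum over $u,v$ is a product of two Gauss sums, and only $O(p)$ pairs are excluded. Hence $G(h,p)\ll1/p$. Moreover, $G(h,p)$ is unchanged when $h$ is multiplied by a non-zero fourth power. Using Gauss sums again, we get $\Psi_2(p,n)\ll p^{-3/2}$ for $p\nmid n$. Therefore
\begin{equation}\label{loc}
 G(h,q)\ll q^{-1+\varepsilon},\qquad\Psi_2(q,n)\ll q^{-3/2+\varepsilon}(q,n)^{1/2},
\end{equation}
and all our singular series converge absolutely.

The Euler factor of $\mathfrak S_k(n)$ at $p$ is positive exactly when $n$ is congruent modulo $p^*$ to a sum of $k$ values of $u^2+v^4$ coprime to $p$. For odd $p$, these values include all quadratic residues and the least non-residue, which is a residue plus $1$. They thus fill more than half of the classes, so every class is such a sum. Modulo $16$ the values are $1,5,9$, and their $k$-fold sums cover all $n\equiv k\pmod4$. Consequently
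\begin{equation}\label{low}
 \mathfrak S_2(n)\gg\prod_{p\mid n}(1-1/p)^C\gg(\log\LL)^{-C}\qquad(n\le x,\ n\equiv2\!\!\pmod4),
\end{equation}
and $\mathfrak S_k(n)\asymp1$ for $k\ge4$ and $n\equiv k\pmod4$.

For odd $n$, the factor of $\mathfrak S(n)$ at $2$ equals $2$. The factor at an odd $p$ is $1+O(p^{-2})$. It is positive, being the mean of $1+\Psi_2(p,n-l)$ over $1\le l<p$. So $\mathfrak S(n)\asymp1$.

\paragraph{The end of the proof.}

Take $Q$ as in Theorem~\ref{T4}, and put $\eta=\LL^{-1}\log\LL$. The integral in the definition of $S^*$ is $O(x^{3/4}(1+x|\theta|)^{-3/4})$. By \eqref{loc},
\begin{equation}\label{mom}
 \int_0^1|S^*|^2\,d\alpha\ll x^{1/2}\LL^\varepsilon,\qquad\int_0^1|S^*|^3\,d\alpha\ll x^{5/4}.
\end{equation}
Completing the singular series and the singular integral, we obtain for $n\le x$
\begin{equation}\label{main}
 \int_0^1S^*(\alpha)^ke(-n\alpha)\,d\alpha=c_k\mathfrak S_k(n)n^{3k/4-1}+O\big(\tau(n)x^{3k/4-1}Q^{-1/4}\big),
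\end{equation}
where $\tau(n)$ may be omitted if $k\ge4$.

The set where $|S|\ge\delta x^{3/4}$ has measure $O(R/x)$, with $R$ the size of a maximal $1/x$-spaced subset. Integrating the bounds \eqref{LV} against $\delta^3\,d\delta$ over $0<\delta\le\eta$, with $A$ large, we find
\[
 \int_0^1\min(|S|,\eta x^{3/4})^4\,d\alpha\ll x^2\LL^{-2+\varepsilon}.
\]
Theorem~\ref{T4} shows that
\[
 |S-S^*|^4+|S-S^*|^2|S^*|^2\ll\min(|S|,\eta x^{3/4})^4+\eta^2x^{3/2}|S^*|^2 .
\]
Together with \eqref{mom}, this gives
\begin{equation}\label{L4norm}
 \int_0^1\big(|S-S^*|^4+|S^2-S^{*2}|^2\big)\,d\alpha\ll x^2\LL^{-2+\varepsilon}.
\end{equation}

Bessel's inequality, \eqref{main} and \eqref{L4norm} now yield \eqref{bin}. The bound for the exceptional set follows from \eqref{bin} and \eqref{low}, applied to dyadic ranges of $n$. This proves Theorem~\ref{T1}.

For Theorem~\ref{T3} take $x=n$. We have
\[
 |S^k-S^{*k}|\ll|S-S^*|^k+|S-S^*||S^*|^{k-1}.
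\]
By Theorem~\ref{T4}, \eqref{mom} and \eqref{L4norm}, the integral of the right side is $O(\eta x^{3k/4-1})$. It remains to use \eqref{main}.

Finally, the sum in Theorem~\ref{T2} is $\sum_{p<n}R_2(n-p)\log p$. Take $x=n$ again. By Cauchy's inequality, \eqref{bin} and \eqref{loc}, it equals
\[
 c_2\sum_{q\le Q}\ \sum_{p<n}\Psi_2(q,n-p)(n-p)^{1/2}\log p+O\big(n^{3/2}\LL^{-1/2+\varepsilon}\big).
\]
By the Siegel--Walfisz theorem, the inner sum is
\[
 \frac23\,\frac{\mu(q)}{\varphi(q)}\,\Psi_2(q,n)\,n^{3/2}+O(n^{3/2}Q^{-2}).
\]
Summation over $q$ gives the asymptotic formula.

For the last assertion we use the theorem of Iwaniec \cite{Iw}. It shows that each of the polynomials $(2k)^2+(2m)^2+1$ and $(2k+1)^2+(2m+1)^2+1$ represents $\gg n\LL^{-3/2}$ primes $p_3<n$. For one of the two polynomials we always have $n-p_3\equiv2\pmod4$. Theorem~\ref{T1} allows only $O(n\LL^{-2+\varepsilon})$ exceptions, so some $n-p_3$ is a sum of two primes of the form $u^2+v^4$. $\square$

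\begin{thebibliography}{99}

\bibitem{BF} A. Balog, J. Friedlander, {\it A hybrid of theorems of Vinogradov and Piatetski-Shapiro}, Pacific J. Math., 156, (1992), 45--62.

\bibitem{Bou} J. Bourgain, {\it On $\Lambda(p)$-subsets of squares}, Israel J. Math., 67, (1989), 291--311.

\bibitem{Dav} H. Davenport, {\it On a principle of Lipschitz}, J. London Math. Soc., 26, (1951), 179--183.

\bibitem{FoI} E. Fouvry, H. Iwaniec, {\it Gaussian primes}, Acta Arith., 79, (1997), 249--287.

\bibitem{FI} J. Friedlander, H. Iwaniec, {\it The polynomial $X^2+Y^4$ captures its primes}, Ann. of Math., 148, (1998), 945--1040.

\bibitem{FI2} J. Friedlander, H. Iwaniec, {\it Asymptotic sieve for primes}, Ann. of Math., 148, (1998), 1041--1065.

\bibitem{GT} B. Green, T. Tao, {\it The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math., 175, (2012), 465--540.

\bibitem{Gri} L. Grimmelt, {\it Vinogradov's theorem with Fouvry--Iwaniec primes}, Algebra Number Theory, 16, (2022); arXiv:1809.10008.

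\bibitem{Iw} H. Iwaniec, {\it Primes represented by quadratic polynomials in two variables}, Acta Arith., 24, (1974), 435--459.

\bibitem{IK} H. Iwaniec, E. Kowalski, {\it Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem{Mato} K. Matom\"aki, {\it The binary Goldbach problem with one prime of the form $p=k^2+l^2+1$}, J. Number Theory, 128, (2008), 1195--1210.

\bibitem{Ter} J. Ter\"av\"ainen, {\it The Goldbach problem for primes that are sums of two squares plus one}, Mathematika, 64, (2018), 20--70.

\bibitem{Tol1} D. I. Tolev, {\it The binary Goldbach problem with arithmetic weights attached to one of the variables}, Acta Arith., 142, (2010); arXiv:0903.3128.

\bibitem{Tol2} D. I. Tolev, {\it The ternary Goldbach problem with arithmetic weights attached to two of the variables}, J. Number Theory, 130, (2010), 439--457.

\bibitem{Vaug} R. C. Vaughan, {\it The Hardy--Littlewood method}, 2nd ed., Cambridge Univ. Press, 1997.

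\bibitem{Vin} I. M. Vinogradov, {\it Representation of an odd number as a sum of three primes}, Dokl. Akad. Nauk SSSR, 15, (1937), 291--294.

\end{thebibliography}

\end{document}
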